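# Universality for spaces of Legendrian and transverse knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite connected CW complex is a homotopy retract of a covering space of some component of the space of Legendrian knots in the standard contact $S^3$. The family of knots realizing it can be chosen null-homotopic through formal Legendrian knots. The same holds in $\mathbb R^3$ and for transverse knots. Consequently, there is one Legendrian knot at which the formally trivial loops contain every finitely presented group, and the formally trivial $k$-spheres form a group of infinite rank for every $k\ge2$.

## 1. Introduction

Give $S^3$ and $\mathbb R^3=S^3\setminus\{pt\}$ the standard contact structure $\xi$. Write $\mathcal L,\mathcal T,\mathcal E$ for the spaces of parametrized Legendrian, positively transverse, and smooth knots, with the $C^\infty$ topology.

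A *formal Legendrian knot* is a smooth knot $\gamma$ together with a homotopy, through nowhere-zero vector fields along $\gamma$, from $\gamma'$ to a section of $\xi$. These form a space $\mathcal{FL}$. A family in $\mathcal L$ is *formally trivial* if it is null-homotopic in $\mathcal{FL}$. The kernel of $\pi_k\mathcal L\to\pi_k\mathcal{FL}$ measures the rigidity of families that smooth topology cannot explain.

### Previous results

Chekanov [Ch] showed that $\pi_0\mathcal L\to\pi_0\mathcal{FL}$ is not injective. Kálmán [Ka] found loops of Legendrian knots that are smoothly contractible but not Legendrian contractible. Sabloff and Sullivan [SS] found such loops of Legendrian spheres in $\mathbb R^{2n+1}$ for $n>1$, and defined invariants of the higher homotopy groups. For further higher-dimensional examples see [OP], and the work of Eliashberg and Kragh announced in [FMP2].

In dimension three the following is known.

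- Fernández, Martínez-Aguinaga and Presas [FMP1] showed that the earlier examples of loops are already nontrivial in $\mathcal{FL}$.
- Casals and Gao [CG] detected infinite groups of loops of Legendrian torus links.
- The homotopy type has been computed for unknots with $tb+|r|=-1$ [FMP2], and for many links with maximal $tb$, including algebraic links [FM]. In these cases the map to the formal space is injective on homotopy groups.
- Martínez-Aguinaga [MA] proved that $\pi_k\mathcal L(S^3)\to\pi_k\mathcal E(S^3)$ is not surjective for $k\ge3$. The same failure occurs for $\mathcal{FL}$.

To my knowledge, no nontrivial element of $\ker(\pi_k\mathcal L\to\pi_k\mathcal{FL})$ was known in the standard $\mathbb R^3$ or $S^3$, for any $k\geq1$.

### New results

Say that a map $f:X\to\mathcal Y$, with $X$ connected, *splits in a cover* if there are a covering space $\widehat{\mathcal Y}$ of the component containing $f(X)$, a lift $\hat f:X\to\widehat{\mathcal Y}$, and a map $\rho:\widehat{\mathcal Y}\to X$ with $\rho\hat f\simeq\mathrm{id}_X$. Such a map is injective on $\pi_1$ and split injective on $\pi_k$ for $k\geq2$.

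**Theorem A.** *For every finite connected CW complex $X$ there is a formally trivial family $f:X\to\mathcal L(\mathbb R^3)$ such that both $f:X\to\mathcal L(S^3)$ and its transverse push-off $f^+:X\to\mathcal T(S^3)$ split in a cover.*

Pulling back the covers gives the same conclusion in $\mathbb R^3$. The family $f^+$ is also formally trivial as a transverse family, by tilting the formal derivative toward the Reeb field.

**Corollary B.** *There is a Legendrian knot $L$ with the following properties. The first two hold in both $\mathbb R^3$ and $S^3$.*

1. *The kernel of $\pi_1(\mathcal L,L)\to\pi_1(\mathcal{FL},L)$ contains every finitely presented group.*
2. *The kernel of $\pi_k(\mathcal L,L)\to\pi_k(\mathcal{FL},L)$ has infinite rank for every $k\geq2$.*
3. *The kernel of $\pi_0\mathrm{Cont}(S^3,L)\to\pi_0\mathrm{Diff}(S^3,L)$ contains every finitely presented group. Here the maps fix $L$ pointwise.*

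In particular, there are formally trivial loops of every finite order. There is also a finite set of formally trivial loops for which no algorithm decides which words in them are contractible.

The knots in Theorem A are complicated, but the method also gives a small example.

**Theorem C.** *There is a Legendrian connected sum $L$ of four left-handed trefoils, with $tb=-22$ and $r=1$, for which the kernel of $\pi_1(\mathcal L,L)\to\pi_1(\mathcal{FL},L)$ contains a free group of infinite rank.*

### The method

A solid torus whose core is a suitable negative torus knot can be thickened in one of two ways, and in both ways only if it is thin. We use $n$ such tori, each containing our knot, as switches. Their states define a map from a cover of the knot space to the cube $[0,1]^n$. We design the knot so that the slice-Bennequin inequality forbids prescribed combinations of states. We then realize enough of the permitted states by moving stabilizations along the knot.

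The prototype at the level of $\pi_0$ is Etnyre and Honda's exchange of stabilizations between negative torus knot summands [EH2]. The use of annuli to convert $tb$ into slice-genus information follows Rudolph [Ru2]. The cube complex in Section 8 is that of Davis [Da].

## 2. Conventions and quoted results

On $\mathbb R^3$ we use $dz-y\,dx$. The stabilization $S_\pm$ lowers $tb$ by one and changes $r$ by $\pm1$. The positive transverse push-off has $sl=tb-r$.

A *box* is the image of $[-1,1]^3$ under a coorientation-preserving contact embedding. A *long knot* in a box is a Legendrian arc equal to the $x$-axis near the boundary. Its invariants are those of its closure. Long knots with Legendrian isotopic closures are related by a contact isotopy supported inside the box [FT].

Solid tori have oriented cores, and any knot isotopic to the core within the torus is also called a core. Nested solid tori are *concentric* if they share a core. Slope $t$ means the Seifert longitude plus $t$ meridians. A *standard neighborhood* of a Legendrian knot $J$ is a solid torus with core $J$ whose boundary is convex with two dividing curves of slope $tb(J)$.

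Besides the usual neighborhood, approximation and isotopy extension theorems, we use the following.

**(T1) Slice-Bennequin inequality [Ru1].** If a transverse link $T\subset S^3$ bounds a smooth oriented surface $F\subset B^4$ without closed components, then $sl(T)\le-\chi(F)$. In particular, Legendrian unknots satisfy $tb+|r|\le-1$.

**(T2) Balls and unknots [El, EF].** A contact embedding of a closed ball $D\subset S^3$ into $S^3$ extends to a contactomorphism of $S^3$. This follows from uniqueness of the tight structure on the complementary ball. Legendrian unknots are classified by $(tb,r)$.

**(T3) Solid tori [Ho].** Any two standard neighborhoods are contactomorphic after a small perturbation of the boundary. Suppose $N$ has convex boundary of dividing slope $\kappa$ and lies concentrically inside a standard neighborhood of $J$. Then $\kappa\le tb(J)$, and:

- for each integer $t\le\kappa$, the torus $N$ has a Legendrian core with $tb=t$;
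- for each integer $t$ with $\kappa<t\le tb(J)$, the torus $N$ lies concentrically inside a standard neighborhood of slope $t$.

**(T4) Negative torus knots [EH1, EH3].** For $e\geq1$, let $\mathcal K_e$ be the $(e+1,-(2e+1))$ torus knot, and put
$$\tau=-(e+1)(2e+1).$$
Its Legendrian representatives are classified by $(tb,r)$. They are the iterated stabilizations of two knots $J_\pm$ with invariants $(\tau,\pm e)$. Moreover, $\mathcal K_e$ is *uniformly thick*: every solid torus with core $\mathcal K_e$ lies concentrically inside a standard neighborhood of a representative with $tb=\tau$.

**(T5) Smooth knot spaces [Ha; BC, Theorem 1.2].** Let $\mathcal E_*\subset\mathcal E(S^3)$ consist of the knots with a fixed initial point and tangent direction. Its components are aspherical.

## 3. Solid tori as switches

A solid torus $N$ has an *envelope* $(t,r)$ if it lies concentrically in the interior of a standard neighborhood of a Legendrian knot with invariants $(t,r)$. This is an open condition on $N$.

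A solid torus with core $\mathcal K_e$ has *type $\pm$* if it has an envelope $(\tau,\pm e)$. By (T4) it has at least one type. It may have both.

**Lemma 3.1.** *Let $N$ have core $\mathcal K_e$.*

(a) *If $N$ has a Legendrian core with invariants $(\tau,\pm e)$, then it has type $\pm$.*

(b) *If $N$ has both types, then for every integer $t$ with $\tau-e<t\le\tau$ it has an envelope $(t,r)$ with $|r|\le2e$.*

*Proof.* Suppose $N$ has an envelope $(t,r)$ and a Legendrian core $J'$. Re-embed the envelope as a neighborhood of the unknot with $tb=-1$. Then $J'$ becomes an unknot with invariants $(tb(J')-t-1,\ r(J')-r)$. By (T1),
$$|r(J')-r|\le t-tb(J').\tag{1}$$
In (a), this rules out the opposite type.

For (b), enlarge $N$ slightly, within both envelopes, so that its boundary is convex of slope $\kappa$. If $\kappa\geq\tau-e+1$, then (T3) gives a core $J'$ with $tb=\tau-e+1$. By (1), both $|r(J')-e|$ and $|r(J')+e|$ are at most $e-1$, which is impossible. Thus $\kappa<\tau-e+1$, and (T3) provides the envelopes. The bound on $r$ follows from (T4). ∎

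Now let $C_1,\dots,C_n$ be copies of the exterior of $\mathcal K_e$ lying in the interiors of disjoint balls. Put
$$N_i=S^3\setminus\operatorname{int}C_i,\qquad M=\bigcap_iN_i.$$
Each $N_i$ is a solid torus, whose core we orient. For a cycle $\gamma$ in $M$, let $\omega_i(\gamma)$ be its class in $H_1(N_i)=\mathbb Z$. For $\mathbf t\in\mathbb Z^n$, let $M(\mathbf t)$ be the Dehn filling of $M$ with slope $t_i+1$ on $\partial N_i$.

**Lemma 3.2 (re-embedding).** *Suppose each $N_i$ has an envelope $(t_i,r_i)$. There is a contact embedding $\iota:M\to S^3$ that extends to a diffeomorphism $M(\mathbf t)\to S^3$ and satisfies*
$$lk(\iota\gamma,\iota\gamma')=lk(\gamma,\gamma')-\sum_i(t_i+1)\,\omega_i(\gamma)\omega_i(\gamma').\tag{2}$$
*For a transverse knot $T\subset M$ with all $\omega_i(T)=1$,*
$$sl(\iota T)=sl(T)-\sum_i(t_i+1-r_i).\tag{3}$$
*The $i$-th filling torus has a Legendrian core $\mu_i$ which is an unknot with $tb=-1$, and $lk(\mu_i,\iota\gamma)=\omega_i(\gamma)$.*

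*Proof.* Take a Legendrian Hopf link whose components both have $tb=-1$. Embed the envelope of $N_i$, preserving coorientation, as a thin neighborhood of the first component. The second component gives $\mu_i$.

The complement of the ball containing $C_i$ is a ball in $N_i$. By (T2) we may compose with a contactomorphism of $S^3$ so that the embedding $\iota_i:N_i\to S^3$ is the identity on this complementary ball. The $\iota_i$ now modify disjoint balls, so they combine to give $\iota$.

The map $\iota_i$ sends slope $t_i$ to $-1$. Hence it sends slope $t_i+1$ to the boundary of a disk in the complement. This gives the filling description and (2).

The change in self-linking under $\iota_i$ depends only on the homology class in the envelope, since it comes from changing the longitude and the trivialization of $\xi$. For the push-off of the Legendrian core, the change is $-1-(t_i-r_i)$. Applying the $\iota_i$ in succession gives (3). ∎

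A *marked knot* is a smooth knot together with such a collection $\mathbf C=(C_1,\dots,C_n)$ in its complement. The balls around the $C_i$ are not part of the data and may meet the knot.

A *label* of a marked knot is a point $v\in[0,1]^n$ such that
$$v_i>0\ \Rightarrow\ N_i\text{ has type }-,\qquad\quad v_i<1\ \Rightarrow\ N_i\text{ has type }+.$$
The labels form a nonempty face of the cube and depend only on $\mathbf C$. A label remains a label after a small perturbation of $\mathbf C$.

**Proposition 3.3 (detection).** *Let $X$ be a finite connected complex. Let $(f(p),\mathbf C(p))_{p\in X}$ be a family of marked Legendrian knots, with a continuous choice of labels $v(p)$. Suppose the family is null-homotopic through marked smooth knots whose initial velocity lies in $\xi$.*

*Let $\mathcal Y$ be the component of $\mathcal L(S^3)$ containing $f(X)$. Suppose $Y\subset[0,1]^n$ contains all labels of all marked knots in this smooth isotopy class whose underlying knot lies in $\mathcal Y$. Then there are a covering $\widetilde{\mathcal Y}\to\mathcal Y$, a lift $\tilde f$, and a map $\Phi:\widetilde{\mathcal Y}\to Y$ with $\Phi\tilde f\simeq v$.*

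*The same conclusion holds for $f^+$ if $Y$ also contains the corresponding labels for its component of $\mathcal T(S^3)$.*

*Proof.* Extend the family over the cone $CX$, and let $(K,\mathbf C)$ be the marked knot at the cone point $*$. Put $\mathcal D=\mathrm{Diff}^+(S^3)$. Isotopy extension gives $h:CX\to\mathcal D$ with $h(*)=\mathrm{id}$ such that $h(p)$ carries $(K,\mathbf C)$ to $(f(p),\mathbf C(p))$.

Label sets are convex and labels persist under perturbation. A partition of unity therefore gives a continuous map $\phi:\mathcal D\to[0,1]^n$ such that $\phi(g)$ is a label of $g(K,\mathbf C)$.

Consider the open set of knots whose initial direction is not the negative Hopf direction. It contains all Legendrian and positively transverse knots. Let $\mathcal U$ be its component containing $K$. Left translation followed by the shortest rotation gives a continuous map $A:\mathcal U\to SO(4)$ with $A_\gamma^{-1}\gamma\in\mathcal E_*$.

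By (T5), the fibration $\mathcal D\to\mathcal E(S^3)$, $g\mapsto g\circ K$, has a section after pullback to the universal cover of the relevant component of $\mathcal E_*$. Multiplying this section by $A$ gives a continuous map on the universal cover of $\mathcal U$,
$$g:\widetilde{\mathcal U}\to\mathcal D,\qquad g(\tilde\gamma)\circ K=\gamma.$$

Lift the cone to $\tilde f:CX\to\widetilde{\mathcal U}$. After multiplying $g$ on the right by a diffeomorphism fixing $K$, we have $g(\tilde f(*))=\mathrm{id}$. Then $p\mapsto h(p)^{-1}g(\tilde f(p))$ maps $CX$ into the stabilizer of $K$ and sends $*$ to the identity. Thus, over $X$, the maps $g\tilde f$ and $h$ are homotopic through maps covering $f$.

Let $\widetilde{\mathcal Y}$ be the preimage of $\mathcal Y$ in $\widetilde{\mathcal U}$, and set $\Phi=\phi\circ g$. Then
$$\Phi\tilde f\simeq\phi h\simeq v$$
in $Y$, where the second homotopy is linear and runs through labels.

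For the transverse statement, lift the push-off homotopy from $f$ to $f^+$ to $\widetilde{\mathcal U}$. The map $\phi\circ g$ takes values in $Y$ along this homotopy and over the transverse component. ∎

### The basic switch

By (T4), $S_-^eJ_+$ and $S_+^eJ_-$ are Legendrian isotopic. So in a box $Q$ we can choose long knots $J_\pm$, thin standard neighborhoods $\nu^\pm$ of them, and one long knot
$$V\subset\nu^+\cap\nu^-,\qquad (tb,r)(V)=(\tau-e,0),$$
whose front in the jet coordinates of $\nu^\pm$ is a line with $e$ small zigzags of sign $\mp$. Let $\nu^0\subset\nu^+\cap\nu^-$ be a thinner standard neighborhood of $V$. All jet coordinates are standard near the ends.

Remove each of these three tubes from a slightly smaller box and round corners. This gives knot exteriors $C^+,C^-,C^0\subset\operatorname{int}Q$, and we can arrange $C^\pm\subset\operatorname{int}C^0$. The complementary solid tori are concentric. Hence there is an isotopy
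$$C(q)\subset C^0,\qquad q\in[0,1],$$
that grows from $C^+$ to $C^0$ and then shrinks to $C^-$. Let $N(q)$ be the complementary solid torus.

By Lemma 3.1(a), $N(0)$ has type $+$ and $N(1)$ has type $-$. A partition of unity gives a continuous label $\varpi(q)\in[0,1]$ for $N(q)$, with $\varpi(0)=0$ and $\varpi(1)=1$.

**Remark 3.4.** Suppose a knot is obtained from an unknot by replacing one straight arc, in each of several switch boxes, by an arc whose closure is a core of the corresponding $N_i$. Suppose it avoids the remaining switch boxes. Then it is unknotted in every $M(\mathbf t)$. Indeed, the filling unknots the core of $N_i$, so it turns the box into a ball in which the arc is unknotted.

## 4. Four trefoils

*Proof of Theorem C.* Take $e=1$, so $\tau=-6$, and put four switches along the standard unknot. Let $\Gamma\subset[0,1]^4$ be the graph spanned by the vertices having one or two coordinates equal to $1$. It is a subdivided complete graph on four vertices, so $\pi_1\Gamma$ is free of rank three.

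At a vertex $v$ of $\Gamma$, put $J_+$ in box $i$ if $v_i=0$, and $J_-$ if $v_i=1$. Add one zigzag outside the boxes: negative if there is one $J_-$, and positive if there are two. The resulting knot has $(tb,r)=(-22,1)$.

Along an edge on which $v_i$ increases, slide the negative zigzag into box $i$, turning $J_+$ into $V$. Then move the marking along $C(q)$. Finally regard $V$ as $J_-$ with a positive zigzag, and slide that zigzag out. This defines a marked Legendrian family $f:\Gamma\to\mathcal L(\mathbb R^3)$ whose labels give a map $\Gamma\to\Gamma$ homotopic to the identity.

In the smooth category, each switch can be operated on its own, by growing the first zigzag and straightening the second. This gives a marked smooth family over the whole cube. Straightening the travelling zigzag homotopes $f$ to the restriction of that family. So $f$ is null-homotopic through marked smooth knots, fixed near a base point.

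Consider any marked Legendrian knot in this isotopy class with the same invariants. A vertex label gives envelopes $(-6,r_i)$ with $r_i=\pm1$. Apply (3), Remark 3.4 and (T1), first as given and then with the orientations of the knot and the cores reversed. We get
$$-3+\sum r_i\le-1,\qquad -1-\sum r_i\le-1.$$
Thus one or two of the $r_i$ are negative. The face of labels therefore lies in $\Gamma$. Proposition 3.3 shows that $\pi_1\Gamma$ injects into $\pi_1\mathcal L(S^3)$, and hence into $\pi_1\mathcal L(\mathbb R^3)$.

The fiber of $\mathcal{FL}\to\mathcal E$ is homotopy equivalent to $\mathrm{Map}(S^1,S^1\times\Omega S^2)$, whose components have abelian fundamental group. Since $f$ is smoothly null-homotopic, the image of $\pi_1\Gamma$ in $\pi_1\mathcal{FL}$ is abelian. So the commutator subgroup of $\pi_1\Gamma$, which is free of infinite rank, is formally trivial. ∎

## 5. Convex combinations of destabilizations

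For Theorem A we need to interpolate among several ways of destabilizing a knot, with arbitrarily many parameters. We do this using helices around a transverse axis.

Let $H=\mathbb R\times\mathbb R^2$ have coordinates $(x,\varrho,\theta)$, where $\varrho$ is the radius and $\theta\in\mathbb R/\mathbb Z$ is the angle. Give it the contact form $(1-\varrho^4)dx+\varrho^2d\theta$. Put $u=\varrho^{-2}-\varrho^2$, with $u=+\infty$ on the axis. Away from the axis the contact structure is
$$\ker(d\theta+u\,dx).$$
Near the Legendrian line $\{u=\theta=0\}$, the functions $(x,-u,\theta)$ are standard jet coordinates. The region $\{u>0\}$, including the axis, is the standard contact $\mathbb R^3$ with form $dx+u^{-1}d\theta$.

The *helix* of a function $\vartheta(x)$ is the Legendrian curve
$$\theta=\vartheta(x),\qquad u=-\vartheta'(x).$$
For any function $k(x)$, the *shear* $(x,u,\theta)\mapsto(x,u-k',\theta+k)$ is a contactomorphism. It is smooth at the axis because $u^{-1/2}$ is a radial coordinate there.

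Suppose a region $\{u\geq u_0(x)\}$, over an interval or a circle, is contact embedded in $S^3$ and meets a Legendrian knot in a helix. Replace this by another helix in the region, with the same ends, for which $\int\vartheta'dx$ is larger by an integer $m$. The smooth knot type is unchanged, since both helices are sections of a disk bundle. The invariants change by
$$\Delta tb=m,\qquad\Delta r=\pm m,\tag{4}$$
with sign $+$ exactly when the embedding preserves coorientation.

To check (4), shear both curves into $\{u>0\}$, where they are ordinary left-handed helices. Each full turn contributes $-1$ to the linking with the push-off along $\partial_\theta$. It also contributes $-1$ to the winding of the tangent vector projected to $\mathbb R^2$.

Put $W=\{u\geq1\}$. For $|\theta|<1/10$, write $\kappa_\lambda(x,u,\theta)=(x,\lambda u,\lambda\theta)$.

**Lemma 5.1.** *There are a constant $d$ and contactomorphisms $G_\lambda$ of $H$, for $0<\lambda\le1$, with the following properties. Each $G_\lambda$ commutes with $x$-translation, is supported in $\{u>0\}$, and changes $x$ by at most $d$. Moreover,*
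$$G_1(W)\subset\{0<u<\infty,\ |\theta|<1/10\},\qquad G_\lambda|_W=\kappa_\lambda G_1|_W.$$

*Proof.* On the open disk $\{u>0\}\subset\mathbb R^2$, put $\eta=u^{-1}d\theta$. A compactly supported diffeomorphism $h$ preserving $d\eta$ lifts to the contactomorphism
$$\hat h(x,\zeta)=(x-S(\zeta),h(\zeta)),\qquad dS=h^*\eta-\eta.$$
If $h$ is supported in a closed subdisk, we take $S$ supported there too.

Let $\Sigma_0$ and $\Sigma_1$ be the sectors $|\theta|<1/10$ and $|\theta-1/3|<1/10$ of $\{0<u<\infty\}$. Both have infinite area. Choose such a map $h_1$ carrying the disk $\{u\geq1\}$ into $\Sigma_1$. Choose another, $h_2$, carrying the image into $\Sigma_0$ and compactly supported in the slit disk $\{0<u<\infty,\ \theta\neq2/3\}$.

Let $\varphi$ be a circle diffeomorphism that is the identity on the angles of $\Sigma_1$ and is $\theta\mapsto\lambda\theta$ on those of $\Sigma_0$. Away from the axis it induces the contactomorphism $\hat\varphi(x,u,\theta)=(x,\varphi'(\theta)u,\varphi(\theta))$. Set
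$$G_\lambda=(\hat\varphi\,\hat h_2\,\hat\varphi^{-1})\,\hat h_1,$$
taking $\varphi=\mathrm{id}$ when $\lambda=1$. The conjugate is supported away from the axis, so it extends by the identity. Since $\hat\varphi$ preserves $x$, the bound on displacement is independent of $\lambda$. On $W$ we have $G_\lambda=\kappa_\lambda\hat h_2\hat h_1$. ∎

Fix an integer $\ell>d+2$. Fix a smooth nondecreasing function $\beta$ equal to $0$ for $x\le-1$ and to $1$ for $x\geq1$.

Given $k\geq1$, take $x\in[0,4\ell(k+1)]$ with the endpoints identified. Put $x_i=4\ell i$ and $\beta_i(x)=\beta(x-x_i)$ for $1\le i\le k$. In this quotient of $H$, the solid torus
$$W^e=\Big\{u\geq1-e\sum_i\beta_i'(x)\Big\}$$
is the union of $W$ and $k$ *bulges*. The $i$-th bulge is $\{|x-x_i|\le1,\ 1-e\beta_i'\le u\le1\}$.

**Proposition 5.2.** *There are long Legendrian unknots $U_+$ and $U_-$ such that the following holds for all $e,k\geq1$ and $\epsilon=\pm$.*

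*Let $c$ be a Legendrian knot with a neighborhood $O$. Let $B_1,\dots,B_k$ be disjoint boxes, each meeting $c$ in a long knot isotopic to $S_\epsilon^eU_\epsilon$. Let $D$ be a closed ball disjoint from them whose interior $c$ crosses, with $c\cap D$ a single arc. Number the boxes in order along $c$, starting from $D$. Then there is a contact embedding $\Theta:W^e\to S^3$, preserving coorientation exactly when $\epsilon=-$, such that:*

(a) *$\Theta(W)\subset O$, and the image of the axis is isotopic to $c$ in $O$.*

(b) *The $i$-th bulge is mapped into $B_i$.*

(c) *The invariants $(tb,r)$ of the image of the helix of $\vartheta=-x$ differ from those of $c$ by amounts depending only on $k$ and $\epsilon$.*

(d) *$\Theta^{-1}(D)$ lies within distance $\ell$ of $x=0$, and the image of every core of $W$ meets $\operatorname{int}D$.*

*Proof.* We treat $\epsilon=-$. The other case follows by using the involution $(x,y,z)\mapsto(x,-y,-z)$ in each box.

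Put $R_e=\{|x|\le\ell,\ u\geq-1-e\beta'(x)\}$. A shear moves $R_0$ into $\{u>0\}$, so $R_0$ embeds in the interior of a box. By Legendrian approximation, choose a long unknot $U_-$ meeting $R_0$ exactly in the line $\{u=\theta=0\}$, oriented by $x$.

Replace this segment by the helix of $-e\beta$. By (4) and (T2), the result is isotopic to $S_-^eU_-$. The shear by $-e\beta$ carries $R_e$ onto $R_0$ and carries the line to this helix. It follows that each $B_i$ contains a copy of $R_e$ meeting $c$ exactly in the line.

Center the $i$-th copy of $R_e$ at $x_i$. Parametrize $c$ by the circle $\{u=\theta=0\}$, compatibly with these copies, so that $c\cap D$ corresponds to $|x|\le1$. The relative Legendrian neighborhood theorem extends these identifications to a contact embedding $j$ of
$$\{|u|,|\theta|\le\delta\}\ \cup\ \bigcup_i(R_e+x_i)$$
for small $\delta$. Shrink $\delta$ so that the first set maps into $O$, its slice $x=0$ maps into $\operatorname{int}D$, and $j^{-1}(D)\subset\{|x|<2\}$.

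For small $\lambda$, the set $G_\lambda(W)$ lies in $\{|u|,|\theta|\le\delta\}$. The map $G_\lambda$ fixes the points with $u\le0$, preserves $\{u>0\}$, and changes $x$ by at most $d$. So it carries the $i$-th bulge into $R_e+x_i$. Hence $\Theta=jG_\lambda$ is defined on $W^e$.

The image of the axis under $G_\lambda$ is a circle parallel to $\{u=\theta=0\}$. Properties (a), (b) and (d) follow. The knot in (c) is the Legendrian satellite of $c$ with a pattern of winding number one. Up to the scaling $\kappa_\lambda$, that pattern depends only on $k$. This proves (c). ∎

## 6. Several strands through one switch

**Lemma 6.1.** *Let a box $Q$ contain $m$ parallel horizontal strands, oriented by $x$ and assigned signs $\epsilon_1,\dots,\epsilon_m$. One can replace the strands, relative to their ends, by a Legendrian tangle disjoint from all the $C(q)$ of the basic switch, and find boxes $B_1,\dots,B_m\subset Q$, such that:*

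(a) *The $k$-th strand, taken alone, has Legendrian type $V\#U_{\epsilon_k}$, and its closure is a core of $N(q)$.*

(b) *$B_k$ meets only the $k$-th strand, in a long knot isotopic to $S_{\epsilon_k}^eU_{\epsilon_k}$.*

(c) *Boxes of the same sign are disjoint. The boxes of sign $-$ avoid $C(0)$, and those of sign $+$ avoid $C(1)$.*

Boxes of opposite signs are allowed to intersect.

*Proof.* Let $g$ be a function on $V$ equal to $1$ near the ends, with exactly $2e$ zeros, all simple. The space of such functions is connected. For small $\delta$, consider the tangle in $\nu^0\subset J^1V$ consisting of the $1$-jets of
$$\delta g,\ 2\delta g,\ \dots,\ m\delta g.$$
The strands are disjoint because $g$ and $g'$ have no common zero. Near $\partial Q$, spread their ends out to the prescribed positions.

Now view $V$ in the coordinates of $\nu^\pm$. Its front has no crossings and has $2e$ cusps. Choose a vector field on the front plane that equals $\partial_z$ near the ends, points to the upper side of the front, and is transverse to the front away from the cusps. Near each cusp, take it constant and tangent to the cusp. Its flow at times $\delta,\dots,m\delta$ produces $m$ disjoint fronts without crossings.

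The contact Hamiltonian of the lifted flow, restricted to $V$, has simple zeros at the cusps and no others. So, in the coordinates of $\nu^0$, these $m$ arcs are the jets of functions $k\delta g_\pm+O(\delta^2)$, where $g_\pm$ is of the same kind as $g$. For small $\delta$ we can remove the error terms linearly and then deform $g_\pm$ to $g$. Thus our tangle is Legendrian isotopic in $\nu^0$, relative to its ends, to the one with disjoint fronts.

In the latter tangle, shrink the zigzags one strand at a time, starting with the lowest, by retracting the wedges that open into the region below the strand. Then gather the $e$ zigzags of each strand in a small box of its own. Since the original zigzags were small, this takes place in $\nu^\pm$.

Pull these boxes back by the ambient contact isotopy. We obtain $m$ disjoint boxes in $\nu^\pm$. Each meets the original tangle in one strand, in a trivial long knot stabilized $e$ times with sign $\mp$.

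For strand $k$, keep the box of sign $\epsilon_k$. Inside it add a copy of $U_{\epsilon_k}$, so close to the strand that it lies in $\nu^0$ and avoids the other strands and their boxes. ∎

## 7. The family

Replace $X$ by a homotopy equivalent finite simplicial complex $\Delta$ with vertices $1,\dots,n$. After barycentric subdivision, $\Delta$ is *flag*: a set of vertices spans a simplex whenever each of its pairs spans an edge. Regard $|\Delta|$ as a subset of $[0,1]^n$ using barycentric coordinates.

Let $\mathcal N$ be the set of pairs that are not edges. We use indices $\sigma\in\{0\}\cup\mathcal N$, and put
$$I_0=\{1,\dots,n\},\quad\epsilon_0=+;\qquad\quad I_\sigma=\sigma,\quad\epsilon_\sigma=-\quad(\sigma\in\mathcal N).$$

Choose disjoint boxes $Q_1,\dots,Q_n$ and a further disjoint ball $D$ in $\mathbb R^3$. Choose a Legendrian link with one smoothly unknotted component for each $\sigma$. Component $\sigma$ is to meet $D$ in one arc, meet $Q_i$ in one horizontal strand if $i\in I_\sigma$, and avoid the other boxes. Such a link exists by Legendrian approximation.

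We will choose an integer $e$ large, and afterwards an integer $w$ large. Below, $O(1)$ denotes a quantity bounded independently of both.

### The tubes

Apply Lemma 6.1 in each $Q_i$, with signs $\epsilon_\sigma$. We obtain a link $\bigcup c_\sigma$, paths of exteriors $C_i(q)$, and boxes $B_{\sigma,i}$. The invariants are
$$tb(c_\sigma)=|I_\sigma|(\tau-e)+O(1),\qquad r(c_\sigma)=O(1).\tag{5}$$

Choose disjoint neighborhoods $O_\sigma\subset\mathbb R^3$ of the $c_\sigma$, avoiding all $C_i(q)$ and all $B_{\sigma',i}$ with $\sigma'\ne\sigma$. Proposition 5.2 gives embeddings $\Theta_\sigma$. Index their bulges and the functions $\beta_i$ by $I_\sigma$, and fix $i_\sigma\in I_\sigma$.

### The weights

For $p\in|\Delta|$, set $q_i(p)=\min(1,\max(0,4np_i-1))$. Define probability vectors $(a_{\sigma,i}(p))_{i\in I_\sigma}$ by normalizing
$$\max\!\big(0,\,p_i-\tfrac1{2n}\big)\quad(\sigma=0),\qquad\quad\max\!\big(0,\,\tfrac1{4n}-p_i\big)\quad(\sigma\in\mathcal N).$$
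Normalization is possible because some $p_i\geq1/n$, and because each $\sigma\in\mathcal N$ contains an index with $p_i=0$. By construction,
$$a_{0,i}>0\Rightarrow q_i=1,\qquad\quad a_{\sigma,i}>0\Rightarrow q_i=0\quad(\sigma\in\mathcal N).\tag{6}$$

### The curves

For $s\in[0,1]$ and $\psi\in\mathbb R/\mathbb Z$, let $\gamma_\sigma(p,s,\psi)$ be the image under $\Theta_\sigma$ of the closed curve
$$u=1-es\sum_ia_{\sigma,i}\beta_i'(x),\qquad
\theta=\psi-x+e\Big(s\sum_ia_{\sigma,i}\beta_i(x)+(1-s)\beta_{i_\sigma}(x)\Big).\tag{7}$$
For $s=1$ this is a helix, so it is Legendrian. For $s=0$ it lies in $W$ and is independent of $p$. Within distance $\ell$ of $x=0$ it is independent of both $p$ and $s$. Distinct values of $\psi$ give disjoint curves.

The curve leaves $W$ only through bulges with $a_{\sigma,i}>0$. By (6) and Lemma 6.1(c), curves with different $\sigma$ are disjoint, and all of them avoid every $C_i(q_i(p))$.

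Let $\Lambda(p,s)$ be the link consisting of:

- the curve $\gamma_0(p,s,0)$;
- for each $\sigma\in\mathcal N$, the $2w$ curves $\gamma_\sigma(p,s,j/2w)$, $0\le j<2w$, with alternating orientations.

By Proposition 5.2(d), its intersection with $D$ is a fixed Legendrian tangle that includes part of every component.

Join all components inside $D$ by
$$b=2w|\mathcal N|$$
oriented Legendrian bands, chosen independently of $(p,s)$. For each band, bring cusps of two different components face to face with compatible orientations, and replace them by two parallel strands. This raises the total $tb$ by one and preserves the total $r$.

Call the resulting knot $f(p,s)$. Parametrize it using $x$ on the moving arcs, with its base point in $D$. Define
$$f(p)=f(p,1),\qquad\mathbf C(p)=\big(C_i(q_i(p))\big)_i,\qquad v(p)=\big(\varpi(q_i(p))\big)_i.$$
Then $v(p)$ is a label of $(f(p),\mathbf C(p))$.

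**Lemma 7.1.** *The family $f$ is formally trivial in $\mathbb R^3$. The marked family is null-homotopic through marked smooth knots, fixed near the base point.*

*Proof.* Let $s$ decrease from $1$ to $0$. Along the curves (7), deform the tangent vector linearly to its projection into $\xi$ along $\partial_\theta$. The $dx$-component stays nonzero, and the deformation is constant wherever the curve is Legendrian. This makes $f(p,s)$ a formal null-homotopy.

For the marked null-homotopy, first decrease $s$ with the markings fixed. The knot now lies in $D\cup\bigcup O_\sigma$, which avoids every $C_i(q)$. Then decrease all the $q_i$ linearly to $0$. ∎

### The invariants

Fix $p_0\in|\Delta|$ and write $\gamma_\sigma=\gamma_\sigma(p_0,1,0)$. By (4), (5) and Proposition 5.2(c),
$$tb(\gamma_\sigma)=|I_\sigma|(\tau-e)+e+O(1),\qquad r(\gamma_0)=-e+O(1).\tag{8}$$

Varying $\psi$ moves a helix along $\partial_\theta$, which is transverse to $\xi$. So the parallel copies of $\gamma_\sigma$ have framing $tb(\gamma_\sigma)$. Their orientations alternate, so their contributions to the total $tb$, the total $r$, and all winding numbers cancel. Hence $\omega_i(f(p))=1$ for all $i$, and
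$$s_0:=tb(f(p))-r(f(p))=n(\tau-e)+2e+b+O(1).\tag{9}$$

## 8. The retraction

Define the cube complex
$$Z=\big\{v\in[0,1]^n:\ \{i:0<v_i<1\}\text{ is empty or a simplex of }\Delta\big\}.$$

**Lemma 8.1.** *Choose $e$ sufficiently large, and then $w$ sufficiently large. Let $(T,\mathbf C)$ be any marked transverse knot that is smoothly isotopic to $(f(p_0),\mathbf C(p_0))$ and has $sl(T)=s_0$. Then all its labels lie in $Z\setminus\{0\}$.*

*Proof.* Use the smooth isotopy to transport the framed curves $\gamma_\sigma$, their parallel copies, and the bands into $M=\bigcap N_i$. The diffeomorphism type of $M$ with the framed link $\bigcup\gamma_\sigma$ is independent of $T$ and of $w$.

Cutting the bands gives a connected cobordism of Euler characteristic $-b$ from $T$ to the link $\Lambda$. For each $\sigma\in\mathcal N$, the $2w$ copies of $\gamma_\sigma$ bound $w$ disjoint oriented annuli near $\gamma_\sigma$.

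*Step 1: the origin is not a label.* Otherwise every $N_i$ has an envelope $(\tau,e)$. Apply Lemma 3.2. By (3) and (9),
$$sl(\iota T)=s_0-n(\tau+1-e)=2e+b+O(1).$$

Build a surface in $B^4$ bounded by $\iota T$, at successively greater depths. First cut the bands. Then cap off all the parallel copies by annuli. Finally cap off $\iota\gamma_0$ by a disk, using Remark 3.4. The surface has Euler characteristic $1-b$, so (T1) gives
$$2e+b+O(1)\le b-1.$$
This is false for large $e$, independently of $w$.

*Step 2: if $\sigma=\{i,j\}\in\mathcal N$, then $N_i$ and $N_j$ cannot both have both types.* Suppose they do. By (8), $tb(\gamma_\sigma)=2\tau-e+O(1)$. For large $e$ we can therefore fix integers $t_i,t_j\in(\tau-e,\tau]$ with
$$(t_i+1)+(t_j+1)=tb(\gamma_\sigma).$$
Fix $e$ large enough for this, for every $\sigma$, and for Step 1.

Lemma 3.1(b) gives envelopes of $N_i$ and $N_j$ with these values. For each other torus, take an envelope with $t=\tau$. All the rotation numbers are bounded by $2e$.

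Apply Lemma 3.2. By (2) and Remark 3.4, $\iota\gamma_\sigma$ is a zero-framed unknot. Its $2w$ parallel copies therefore form an unlink.

Let $k=|lk(\iota\gamma_0,\iota\gamma_\sigma)|$. Let $\mu$ consist of $k$ contact-framed Legendrian copies of $\mu_i$ in the filling torus, oriented so that
$$lk(\iota\gamma_0\cup\mu,\ \iota\gamma_\sigma)=0.$$
Then $\iota\gamma_0\cup\mu$ bounds an oriented surface $F_0$, without closed components, in the exterior of $\iota\gamma_\sigma$. The smooth link $\iota\gamma_0\cup\iota\gamma_\sigma\cup\mu$ is determined by the Dehn filling. Thus $k$ and $\chi(F_0)$ can be taken independent of $T$ and $w$.

Let $T'$ be the union of $\iota T$ and the transverse push-off of $\mu$. This push-off has self-linking number $-k^2$, and its linking number with $\iota T$ is $\pm k$. By (3) and (9),
$$sl(T')\geq sl(\iota T)-k^2-2k\geq b-A,$$
where $A$ is independent of $T$ and $w$.

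Build a surface in $B^4$ bounded by $T'$ in four stages:

1. Cut the bands.
2. Cap off the copies of $\iota\gamma_{\sigma'}$, for $\sigma'\in\mathcal N\setminus\{\sigma\}$, by annuli.
3. Cap off $\iota\gamma_0\cup\mu$ by $F_0$.
4. Cap off the remaining unlink by $2w$ disks.

This surface has no closed components, and its Euler characteristic is $-b+\chi(F_0)+2w$. By (T1),
$$b-A\le b-\chi(F_0)-2w.$$
This is false for large $w$. There are finitely many $\sigma$, so one $w$ works for all of them.

If $v$ is a label and $0<v_i<1$, then $N_i$ has both types. By Step 2, any two such indices span an edge of $\Delta$. Since $\Delta$ is flag, $v\in Z$. By Step 1, $v\neq0$. ∎

**Lemma 8.2.** *The inclusion $|\Delta|\to Z\setminus\{0\}$ splits in a cover.*

*Proof.* The link of every vertex of $Z$ is the flag complex $\Delta$. By Gromov's link condition and the Cartan–Hadamard theorem [BH, II.5.20 and II.4.1], the universal cover $\pi:\widetilde Z\to Z$ is CAT(0).

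The union of the cubes containing $0$ is contractible and contains $|\Delta|$. Lift it to $\widetilde Z$, and let $\tilde0$ be the lifted origin. Geodesics in $\widetilde Z$ are unique and depend continuously on their endpoints. Sending a point to the initial direction of the geodesic from $\tilde0$ to that point gives a continuous map
$$\widetilde Z\setminus\pi^{-1}(0)\longrightarrow\operatorname{Lk}(\tilde0)\cong|\Delta|.$$
Straight segments in a cube are geodesics, so this map is the identity on the lifted copy of $|\Delta|$. ∎

*Proof of Theorem A.* Choose $e$ and $w$ as in Lemma 8.1. By Lemma 7.1, $f$ is formally trivial and has the marked null-homotopy required in Proposition 3.3.

A sufficiently small transverse push-off of a marked Legendrian knot keeps its marking, and hence its labels. Lemma 8.1 therefore allows $Y=Z\setminus\{0\}$ for both the Legendrian and the transverse components. We obtain $\Phi:\widetilde{\mathcal Y}\to Y$ with $\Phi\tilde f\simeq v$.

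The vector $v(p)$ is nonzero, and its support is contained in that of $p$. So the segment from $v(p)$ to $p$ stays in $Z\setminus\{0\}$. Hence $\Phi\tilde f$ is homotopic to the inclusion in Lemma 8.2.

Pull back the cover in that lemma by $\Phi$, and lift this homotopy. This gives a cover $\widehat{\mathcal Y}\to\widetilde{\mathcal Y}$, a lift $\hat f$, and a map $\rho:\widehat{\mathcal Y}\to|\Delta|$ with $\rho\hat f\simeq\mathrm{id}$. Since $\mathcal Y$ is locally contractible, the composite $\widehat{\mathcal Y}\to\mathcal Y$ is a covering. The same argument applies to $f^+$. ∎

*Proof of Corollary B.* By Higman [Hi], there is a finitely presented group $G$ containing every finitely presented group. Let $X_G$ be a finite presentation complex for $G$. Apply Theorem A to
$$X=X_G\vee S^1\vee S^2,$$
and let $L$ be the knot at the base point. This proves (1).

The space $X$ retracts onto $S^1\vee S^2$, whose universal cover is homotopy equivalent to an infinite wedge of $2$-spheres. The rational homotopy groups of that wedge form a free graded Lie algebra on infinitely many generators coming from $\pi_2$. They are therefore infinite-dimensional in every degree $k\geq2$. This proves (2).

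For (3), use the fibration $\mathrm{Cont}(S^3)\to\mathcal L(S^3)$, $g\mapsto g\circ L$; see, for example, [CN]. The kernel of the connecting homomorphism
$$\pi_1(\mathcal L(S^3),L)\to\pi_0\mathrm{Cont}(S^3,L)$$
is the image of $\pi_1\mathrm{Cont}(S^3)$. This image is central, as it is for any orbit map. Since $\pi_1X=G*\mathbb Z$ has trivial center, it injects into $\pi_0\mathrm{Cont}(S^3,L)$. Its image in $\pi_0\mathrm{Diff}(S^3,L)$ is trivial because $f$ is smoothly null-homotopic. ∎

**Remark 8.3.** Passing to oriented unparametrized knots, as in [SS], is injective on $\pi_k$ for $k\geq2$ and has central kernel on $\pi_1$. So the subgroups in Corollary B(1) and (2) survive there.

**Remark 8.4.** The obstruction in Lemma 8.1 uses only the marked smooth type and $tb-r$. Theorem A therefore still holds after adding any number of negative stabilizations inside $D$. Stabilized knots have no linear-at-infinity generating family and have vanishing Legendrian contact homology. So these families cannot be detected by the invariants of [SS] or [Ka].
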